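\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\Hom}{\mathrm{Hom}}

\title{On the Chern numbers of projective varieties in a homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Chern numbers of smooth complex projective varieties are oriented homotopy invariants and, in complex dimension at least nine, which are fixed by the homotopy type up to finite ambiguity. In each dimension at least three we find a homotopy type containing infinitely many homeomorphism types of such varieties.
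\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

By a {\em variety} we mean a smooth connected complex projective variety. For a closed manifold $M$ of real dimension $2n$, let $\sV(M)$ be the class of varieties homotopy equivalent to $M$. The {\em projective manifold set} of $M$ is
$$ \sM_{\proj}(M) := \sV(M)/\text{homeomorphism}. $$
It is a subset of the manifold set $\sM(M)$ of Crowley and Macko \cite{CM}.

{\em Throughout, a Chern number means a rational linear combination of the usual Chern numbers in a fixed complex dimension $n$.} We call a Chern number $\lambda$ {\em homotopy invariant} if it agrees on any two varieties related by an orientation preserving homotopy equivalence. We call it {\em homotopy bounded} if $\lambda(\sV(M))$ is finite for every $M$. The Euler characteristic and the signature are homotopy invariant. The numbers
$$ \chi^p(X) := \chi(X,\Omega^p_X) = \sum_q (-1)^q h^{p,q}(X) $$
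are Chern numbers by Riemann--Roch, and they are homotopy bounded by Hodge theory.

\begin{ques} \label{ques:main}
Which Chern numbers are homotopy invariant, and which are homotopy bounded?
\end{ques}

The first half of this question is the homotopy case of Hirzebruch's problem on the topological invariance of Chern numbers \cite[Problem 31]{Hi}. Kahn \cite{Ka} solved the homotopy case for almost complex manifolds. For varieties, Kotschick solved the homeomorphism and diffeomorphism cases.

\begin{thm}[{\cite[Theorem 1]{Ko12}}] \label{thm:K}
A Chern number is invariant under orientation preserving diffeomorphisms of varieties if and only if it is a linear combination of the Euler characteristic and the Pontryagin numbers.
\end{thm}

This leaves the Pontryagin numbers undecided in the homotopy case. Surgery changes them within a homotopy type, but it does not produce varieties. Our first result completes the answer.

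\begin{thm} \label{thmA}
A Chern number is homotopy invariant if and only if it is a linear combination of the Euler characteristic and the signature.
\end{thm}

The second half of Question~\ref{ques:main} is the homotopy case of Kotschick's problem of finding the Chern numbers which the topology fixes up to finite ambiguity \cite{Ko08, Ko12}. Kotschick proved that only combinations of the $\chi^p$ are bounded in terms of the Betti numbers \cite[Theorem 4]{Ko12}. Our main result says that, in high dimensions, knowing the whole homotopy type bounds nothing more. We write $s_n$ for the Thom--Milnor number, which is given by the sum of the $n$-th powers of the Chern roots.

\begin{thm} \label{thmB}
If $n \geq 9$, the following are equivalent for a Chern number $\lambda$:
\begin{enumerate}
\item $\lambda$ is homotopy bounded;
\item $\lambda(\sV(M))$ is finite for every simply connected $M$;
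\item $\lambda$ is a linear combination of the $\chi^p$.
\end{enumerate}
If $3 \leq n \leq 8$, then (2) implies that $\lambda$ is a linear combination of the $\chi^p$ and $s_n$.
\end{thm}

\begin{rem}
For $n \geq 9$ the homotopy bounded Chern numbers thus form a space of dimension $\lfloor n/2 \rfloor + 1$. The best earlier upper bound known to us is $p(n)-p(n-1)+\lfloor (n+1)/2 \rfloor$, where $p$ is the partition function; it follows from work of Schreieder and Tasin \cite{ST16}. For $n \leq 2$ the $\chi^p$ span all Chern numbers. For $3 \leq n \leq 8$ we do not decide whether the one remaining number $s_n$ is homotopy bounded.
\end{rem}

\subsection{The cardinality of the projective manifold set}

Our starting point is the proof in \cite[Section 3]{CM} that $\sM(M)$ is infinite whenever $M$ is simply connected, of dimension at least five, and has infinite structure set. There, surgery moves the Hirzebruch $L$-class through an affine lattice while the homotopy type stays fixed. The divisibility of the class is unbounded on this affine lattice, and no self-equivalence can change it.

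We move characteristic classes by algebraic means instead. The class of the branch divisor of a double cover, or of the discriminant of a conic bundle, enters the characteristic classes of the total space. We arrange for it to disappear from the cohomology ring after a change of generators. It can then move through a lattice while only finitely many homotopy types occur. In Theorem~\ref{thmB} this motion is detected by Chern numbers. Detecting it by divisibility, as in \cite{CM}, gives the following result.

\begin{thm} \label{thmC}
For every $n \geq 3$ there is a simply connected closed $2n$-manifold $M$ with $|\sM_{\proj}(M)| = \infty$.
\end{thm}

The bound on $n$ is sharp, since homotopy equivalent simply connected closed smooth $4$-manifolds are homeomorphic \cite{Fr}.

\subsection{Further discussion}

The use of cobordism rings in this subject goes back to Kahn \cite{Ka} and Kotschick \cite{Ko12}. Schreieder and Tasin \cite{ST16} found the first smooth manifolds carrying algebraic structures with unbounded Chern numbers. They used projective bundles over bases whose first Chern class varies. Section~\ref{sec:decomposable} extends their device from the first Chern class to the higher ones, and its case $k=1$ is already covered by their work. That device cannot change $s_n$, which is why Section~\ref{sec:milnor} needs a different construction.

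Comparing complete intersections by manipulating power sums of their degrees is an idea of Libgober and Wood \cite{LW}. We combine it with the homotopy classification of Fang \cite{Fa}. Friedman and Morgan \cite{FM} used multiple elliptic fibres to make a canonical class highly divisible, and Section~\ref{sec:infinite} does the same for a discriminant. In the direction opposite to Theorem~\ref{thmC}, Schreieder and Tasin \cite{ST19} found many $6$-manifolds with the homotopy type, but not the homeomorphism type, of a K\"ahler manifold.

We end with the question left open by Theorem~\ref{thmB}. For $n=3$, a positive answer would also solve Kotschick's problem about $c_1^3$; see \cite[Problem 1]{Ko08} and \cite{CT}.

\begin{ques}
Is $s_n$ homotopy bounded for some $n$ with $3 \leq n \leq 8$?
\end{ques}

Section~\ref{sec:prelim} collects background material. Theorem~\ref{thmA} is proved in Section~\ref{sec:invariant}, Theorem~\ref{thmB} in Sections~\ref{sec:decomposable} and~\ref{sec:milnor}, and Theorem~\ref{thmC} in Section~\ref{sec:infinite}.

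\section{Cobordism and homotopy preliminaries} \label{sec:prelim}

For a complex vector bundle $E$, let $s_j(E)$ be the sum of the $j$-th powers of its Chern roots, and put $s_j(X) := s_j(TX)$. We identify classes of top degree with numbers.

Suppose that line bundles on a variety $B$ have first Chern classes $\rho_1,\dots,\rho_m$. We write $\PP(\rho_1,\dots,\rho_m)$ for the bundle of lines in their sum, and $\eta$ for the class of $\sO(1)$. The homogeneous coordinates are sections of line bundles with classes $\eta+\rho_i$, and these classes are the stable Chern roots of the vertical tangent bundle. The cohomology ring and integration over the fibre are given by
\begin{equation} \label{eq:bundle}
H^*(B;\Z)[\eta]\Big/\prod_i(\eta+\rho_i), \qquad \sum_{j \geq 0}\eta^{j} \longmapsto \prod_i (1+\rho_i)^{-1}.
\end{equation}
If $\pi \colon X \to P$ is a double cover branched along a smooth divisor of class $2\eta$, then
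\begin{equation} \label{eq:cover}
s_j(X) = \pi^*\bigl(s_j(P) + (1-2^j)\eta^j\bigr).
\end{equation}

Let $R := \Q[a_1,a_2,\dots]$, with $a_j$ of degree $j$. For a variety $X$ of dimension $n$ put
$$ Q(E) := \exp\Bigl(\sum_j a_j s_j(E)\Bigr), \qquad [X] := \int_X Q(TX) \in R_n. $$
Then $[X \times Y] = [X][Y]$, and Chern numbers are the linear forms on $R_n$. This is the usual description of the rational complex cobordism ring. An element of $R_j$ is {\em indecomposable} if $s_j$, the coefficient of $a_j$, is non-zero on it. Any choice of one indecomposable element in each degree freely generates $R$, and the classes $[\PP^j]$ are one such choice.

Let $J_n \subset R_n$ be the common kernel of the $\chi^p$. The genus $\chi_y = \sum \chi^p y^p$ is multiplicative, so $J := \bigoplus J_n$ is an ideal.

\begin{lem} \label{lem:algebra}
Let $y_k \in R_k$, $k \geq 1$, and $z_l \in J_l$, $l \geq 3$, be indecomposable. If $n \geq 3$ and $\lambda \colon R_n \to \Q$ vanishes on all multiples of the products $y_kz_l$, then $\lambda$ is a linear combination of the $\chi^p$ and $s_n$.
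\end{lem}

\begin{proof}
The ring $R$ is freely generated by $[\PP^1]$, $[\PP^2]$ and the $z_l$. The polynomials
$$ \chi_y([\PP^1]^{n-2j}[\PP^2]^j) = (1-y)^{n-2j}(1-y+y^2)^j $$
vanish to distinct orders at $y=1$, so they are linearly independent. Hence the $z_l$ generate $J$. The $y_k$ generate the ideal $R_+$ of elements of positive degree, so $\lambda$ vanishes on $(R_+J)_n$. The same is true of $s_n$. As $J_n = (R_+J)_n \oplus \Q z_n$ and $s_n(z_n) \neq 0$, some $\lambda - cs_n$ vanishes on $J_n$.
\end{proof}

We control homotopy types through cohomology rings. The next lemma is a form of Sullivan's finiteness theorems \cite{Su}. We derive the version we need from two published results.

First, varieties are formal \cite{DGMS}, \cite[Section 12]{Su}. So every isomorphism between the rational cohomology rings of two simply connected varieties is induced by a rational homotopy equivalence.

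Second, let $K$ be a finite simply connected complex. The homologically trivial self-equivalences of its rationalisation form the rational points of a unipotent algebraic group $U$, which acts algebraically on the rational homotopy groups. The homologically trivial self-equivalences of $K$ map onto an arithmetic subgroup $\Gamma \subset U(\Q)$; see \cite[Theorems 6.1 and 10.3]{Su}.

\begin{lem} \label{lem:finite}
Suppose that in a collection of simply connected varieties the graded groups $H_*(X;\Z)$ and the graded rings $H^*(X;\Z)/\mathrm{tors}$ fall into finitely many isomorphism classes. Then the collection contains only finitely many homotopy types.
\end{lem}

\begin{proof}
We first note a property of unipotent groups. In a representation $V$ of $U$, the points of a $\Gamma$-invariant lattice which lie in one $U(\Q)$-orbit form finitely many $\Gamma$-orbits. To see this, choose a fixed line $V_1 \subset V$. By induction on the dimension it suffices to consider the points over one vector of $V/V_1$. The stabiliser $U'$ of this vector acts on the fibre by translations. If these are all trivial, the orbit meets the fibre at most once. Otherwise the Zariski dense subgroup $\Gamma \cap U'$ contains a non-trivial translation, and so it has finitely many orbits of lattice points in the fibre.

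We may assume that all the groups and rings in the lemma are isomorphic to those of one variety $X_0$. Put $H_i := H_i(X_0;\Z)$. For each $X$, choose a marking $H_*(X;\Z) \cong H_*$ which is rationally induced by a rational equivalence with $X_0$. Choose also a homology decomposition $X^{(2)} \subset X^{(3)} \subset \cdots$. Thus $X^{(2)}$ is a Moore space, and $X^{(j+1)}$ is the cone of a homologically trivial map
$$ \alpha_X \colon M(H_{j+1},j) \to X^{(j)}. $$
Rationally, the $X^{(j)}$ are the skeleta of a minimal cell structure. So our rational equivalences restrict to them and respect the maps $\alpha_X$.

We claim that the $X^{(j)}$ have finitely many marked homotopy types. This is clear for $j=2$. For the inductive step, consider those $X$ for which $X^{(j)}$ is a given marked complex $K$. The rationalised attaching maps lie in one $U(\Q)$-orbit in $\Hom(H_{j+1},\pi_j(K) \otimes \Q)$, and they lie in the lattice of integral homomorphisms. Hence they form finitely many $\Gamma$-orbits. Each comes from only finitely many homotopy classes $\alpha_X$, because the homotopy groups of $K$ are finitely generated. This proves the claim, and taking $j$ large proves the lemma.
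\end{proof}

\section{Determining when a Chern number is homotopy invariant} \label{sec:invariant}

In this section we prove Theorem~\ref{thmA}. We use the following theorem of Fang \cite{Fa}. Let $n>2$ be even, and consider two $n$-dimensional complete intersections with the same total degree, which has no prime factor less than $(n+3)/2$. They are homotopy equivalent if and only if their Euler characteristics and their signatures agree. Such an equivalence preserves orientations, since it preserves the hyperplane class up to sign and $n$ is even.

\begin{lem} \label{lem:ci}
For every even $n \geq 4$ there are $n$-dimensional complete intersections $X$ and $X'$ of the same oriented homotopy type with $s_n(X) \neq s_n(X')$.
\end{lem}

\begin{proof}
For a complete intersection with degrees $d_1,\dots,d_r$ and hyperplane class $h$ we have
$$ s_i(X) = \sigma_i h^i, \qquad \sigma_i := n+1+\sum_j (1-d_j^i), \qquad h^n = d := \prod_j d_j. $$
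The Euler characteristic and the signature are $d$ times the parts of weight $n$ of
$$ \exp\Bigl(\sum_i (-1)^{i-1}\sigma_i/i\Bigr) \qquad \text{and} \qquad \exp\Bigl(\sum_{i \text{ even}} l_i\sigma_i\Bigr). $$
Here $\log(z/\tanh z) = \sum l_iz^i$. For even $i$ the number $l_i$ is a non-zero multiple of the Bernoulli number $B_i$, so it is non-zero.

Suppose we keep $d$ and $\sigma_1,\dots,\sigma_{n-3}$ fixed and add $\alpha,\beta,\gamma$ to $\sigma_{n-2},\sigma_{n-1},\sigma_n$. Put $\bar\sigma := \sigma_2$ if $n>4$, and $\bar\sigma := \sigma_2+\alpha/2$ if $n=4$. The signature and the Euler characteristic are unchanged precisely when
\begin{equation} \label{eq:ci}
l_n\gamma + l_2l_{n-2}\,\alpha\bar\sigma = 0, \qquad
\frac{\sigma_1\beta}{n-1} = \frac{\gamma}{n} + \frac{\alpha(\sigma_1^2-\bar\sigma)}{2(n-2)}.
\end{equation}
We shall realise a solution with $\gamma \neq 0$.

Fix a prime $p>n$. The functions $1,e,p^e,p^{2e},\dots,p^{ne}$ of the positive integer $e$ are linearly independent, so their vectors of values span $\Q^{n+2}$. Write a multiple of a coordinate vector as an integral combination of these vectors, and separate the positive and negative terms. This gives an integer $N>0$ and, for each $i \in \{n-2,n-1,n\}$, two lists of powers of $p$ with the following properties. They have the same length and the same product. Their $j$-th power sums agree for $1 \leq j \leq n$, $j \neq i$, and their $i$-th power sums differ by $N$. Multiplying all entries by $p^e$ preserves these properties, with $Np^{ie}$ in place of $N$.

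Given $E$, let the degrees of $X$ consist of $p^n$ copies of both rescaled lists, for each of the three values of $i$ and each $0 \leq e<E$. We may exchange a copy of a list for its partner. By expansion in base $p^i$, such exchanges realise every triple of multiples of $N$ with
\begin{equation} \label{eq:box}
|\alpha| < Np^{(n-2)E}, \qquad |\beta| < Np^{(n-1)E}, \qquad |\gamma| < Np^{nE}.
\end{equation}

For large $E$ the numbers $\sigma_1$ and $\sigma_2$ are negative, of sizes $O(p^E)$ and $O(p^{2E})$. Put $\alpha := N'\sigma_1$ and define $\gamma$ and $\beta$ by \eqref{eq:ci}. The factor $\sigma_1$ cancels from the second equation. So all three numbers are multiples of $N$ for a suitable positive integer $N'$ independent of $E$. They have sizes
$$ \alpha = O(p^E), \qquad \beta = O(p^{2E}), \qquad \gamma = O(p^{3E}), $$
and therefore satisfy \eqref{eq:box} for large $E$. Finally $\gamma \neq 0$, since $\alpha$ and $\bar\sigma$ are negative. The total degree is a power of $p$, so Fang's theorem applies.
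\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\lambda$ be homotopy invariant. By Theorem~\ref{thm:K}, after subtracting a multiple of the Euler characteristic we may assume that $\lambda$ is a combination of Pontryagin numbers. For odd $n$ it is then zero.

Let $n$ be even. For even $j \geq 4$, let $b_j$ be the difference of the two varieties of dimension $j$ given by Lemma~\ref{lem:ci}. Since $s_j(b_j) \neq 0$, the ring $\Omega^{SO}_* \otimes \Q$ is generated by $\PP^2$ and the $b_j$. As a vector space it is spanned by products of projective spaces. Hence both $\lambda$ and the signature vanish on all multiples of the $b_j$. They are therefore determined by their values on $(\PP^2)^{n/2}$, and $\lambda$ is a multiple of the signature. The converse is clear.
\end{proof}

\section{Determining the homotopy bounded Chern numbers modulo $s_n$} \label{sec:decomposable}

In this section we prove the following part of Theorem~\ref{thmB}.

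\begin{thm} \label{thm:mod-sn}
If $n \geq 3$ and $\lambda(\sV(M))$ is finite for all simply connected $M$, then $\lambda$ is a linear combination of the $\chi^p$ and $s_n$.
\end{thm}

We start with notation which is also used in the next section. Let $S$ be the blow-up of $\PP^2$ in two points, with the usual basis $\ell,e_1,e_2$ of $H^2(S;\Z)$ and point class $\omega$. Put $H := -K_S$ and $c := \ell-e_1$. Then $H$ is very ample, $c^2=0$ and $H \cdot c = 2$. The Eichler transformations
$$ \theta_t(a) := a + 2t(a \cdot c)e_2 - 2t(a \cdot e_2)c + 2t^2(a \cdot c)c, \qquad t \in \Z, $$
define an action of $\Z$ on the ring $H^*(S;\Z)$ which fixes $\omega$. We put
$$ v_t := \theta_t(e_2) = e_2+2tc, \qquad \text{so that} \quad v_t^2=-\omega, \quad H \cdot v_t = 1+4t. $$

For $k \geq 1$ put $G := 2(k+5)H$; the factor is chosen for use in Section~\ref{sec:milnor}. Let $h$ be the hyperplane class of $\PP^{k-1}$. Let $f(x_1,\dots,x_k)$ be a general quadratic form with coefficients in $H^0(S,\sO(2G))$. It defines a smooth ample divisor of class $2(G+h)$ in $S \times \PP^{k-1}$. We let
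$$ Y_k \to S \times \PP^{k-1} $$
be the double cover branched along this divisor.

By a theorem of Cornalba \cite{Co}, a cyclic cover of a $d$-dimensional variety branched along a smooth ample divisor induces isomorphisms on $\pi_i$ for $i<d$ and a surjection on $\pi_d$. Together with Poincar\'e duality, this shows that $Y_k$ is simply connected and has torsion-free cohomology. It also shows that the anti-invariant part $K$ of $H^*(Y_k;\Z)$ lies in the middle degree $k+1$. In particular
\begin{equation} \label{eq:kills}
H^{>0}(S \times \PP^{k-1};\Z) \cdot K = 0.
\end{equation}

\begin{lem} \label{lem:Y}
For infinitely many $t$ the ring $H^*(Y_k;\Z)$ has an automorphism taking $v_0$ to $v_t$. Moreover, the element $y_k := \int_{Y_k} Q(TY_k)\,c \in R_k$ is indecomposable.
\end{lem}

\begin{proof}
Let $\theta_t$ act on $\Lambda := H^*(S \times \PP^{k-1};\Z) \oplus K$ by fixing $h$ and $K$. Products of elements of $K$ lie in the top degree. With \eqref{eq:kills}, this shows that $\theta_t$ is a ring automorphism of $H^*(Y_k;\Q)$. The action permutes the finitely many lattices between $\Lambda$ and $\frac12\Lambda$, one of which is $H^*(Y_k;\Z)$. This gives the first statement.

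By \eqref{eq:cover}, the number $s_k(Y_k)\,c$ equals $2k(1-2^k)\,G \cdot c$ for $k \geq 2$, and $2(H-G) \cdot c$ for $k=1$. Neither is zero.
\end{proof}

Now let $l \geq 3$, and choose $r \in \{1,2\}$ with $r \equiv l \bmod 2$. Let $\xi$ be the hyperplane class of $\PP^{l-r-1}$. For a variety $Y$ with a line bundle of class $v$, we form the $\PP^r$-bundle
$$ E_l(Y,v) := \PP(0,\dots,0,\xi+v) \to \PP^{l-r-1} \times Y. $$

\begin{lem} \label{lem:E}
There is an indecomposable $z_l \in J_l$ such that, for all $k$ and $t$,
$$ [E_l(Y_k,v_t)] = [E_l(Y_k,v_0)] + 2t\,y_kz_l. $$
\end{lem}

\begin{proof}
Apply $Q$ to the vertical tangent bundle of $E_l(Y,v) \to Y$ and integrate over the fibre. By \eqref{eq:bundle} the result is a power series
$$ \phi_0+\phi_1v+\phi_2v^2+\cdots $$
whose coefficients $\phi_j \in R_{l-1+j}$ do not depend on $Y$ or $v$. On $Y_k$ we have $v_t = v_0+2tc$, $v_t^2=v_0^2$ and $v_t^3=0$. So the formula holds with $z_l := \phi_1$.

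Taking $Y=\PP^1$ gives $z_l = [E_l(\PP^1,\mathrm{pt})]-[E_l(\PP^1,0)]$. Both terms are $\PP^r$-bundles over the same base, so $z_l \in J_l$. The second term is a product, so $s_l$ vanishes on it. On the first term put $b := \xi+\mathrm{pt}$. The relation $\eta^r(\eta+b)=0$ and the equality $b^{l-r}=l-r$ on the base give
$$ s_l(z_l) = r\eta^l+(\eta+b)^l = \Bigl(r(-1)^{l-r}+\binom{l-1}{r-1}\Bigr)(l-r) > 0. \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod-sn}]
Let $Z$ be a product of projective spaces of dimension $n-k-l$. By Lemma~\ref{lem:Y} and \eqref{eq:bundle}, infinitely many of the simply connected varieties $E_l(Y_k,v_t) \times Z$ have isomorphic integral cohomology rings. By Lemma~\ref{lem:finite}, infinitely many of them are homotopy equivalent. Lemma~\ref{lem:E} now forces $\lambda(y_kz_l[Z])=0$. The classes $[Z]$ span $R_{n-k-l}$, so Lemma~\ref{lem:algebra} applies.
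\end{proof}

\section{Examples where the homotopy type is fixed but $s_n$ is unbounded} \label{sec:milnor}

In this section we complete the proof of Theorem~\ref{thmB}. Let $n = k+8$ with $k \geq 1$, and keep the notation of Section~\ref{sec:decomposable}. Put $m := k+5$ and $g := kH$, so that
\begin{equation} \label{eq:g}
2mg = kG.
\end{equation}

Let $\xi$ now denote the point class of $\PP^1$. For $v \in H^2(S;\Z)$ put $\alpha := 2\xi+v$ and $\beta := 3\xi-v$. We define a tower
$$ X(v) \to P(v) \to B(v) \to S \times \PP^1. $$
The fourfold $B(v)$ is the bundle $\PP(\alpha,-\alpha)$, with coordinates $u_+,u_-$. We write $\delta$ for the class of its $\sO(1)$, so that $\delta^2=\alpha^2$. Over $B(v)$ we take
$$ P(v) := \PP(\underbrace{-G,\dots,-G}_{k},\,-\delta,\ \delta+g,\ -\delta-g,\ \beta,\ -\beta), $$
with coordinates $x_1,\dots,x_k,w,p_+,p_-,q_+,q_-$. We call these $m$ classes $\rho_1,\dots,\rho_m$, and we write $\eta$ for the class of $\sO(1)$. Finally, $X(v)$ is the double cover of $P(v)$ given by
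\begin{equation} \label{eq:X}
x_0^2 = f(x_1,\dots,x_k) + u_+u_-w^2 + p_+p_- + q_+q_-.
\end{equation}
Every term on the right is a section of the line bundle with class $2\eta$.

The branch divisor is smooth. Indeed, at a singular point we would have $p_\pm=q_\pm=0$. The derivatives in $u_\pm$ give $u_\mp w^2=0$, and so $w=0$. We would then have a singular point of $\{f=0\} \subset S \times \PP^{k-1}$, and there is none. Thus $X(v)$ is a variety of dimension $m+3=n$. It is rational, since \eqref{eq:X} is linear in $p_+$, and so it is simply connected.

We write $X_t := X(v_t)$ and $P_t := P(v_t)$. Theorem~\ref{thmB} follows quickly from the next two lemmas.

\begin{lem} \label{lem:sn}
We have $s_n(X_t) = s_n(X_0) + 32nk(1-2^n)\,t$.
\end{lem}

\begin{lem} \label{lem:ring}
The rings $H^*(X_t;\Z)$ are torsion-free and fall into finitely many isomorphism classes.
\end{lem}

Both proofs rest on a change of generator which hides the class $H$ from the cohomology of $P_t$. We put $\zeta := \eta-2g$.

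\begin{lem} \label{lem:P}
There is an orientation preserving ring isomorphism $\psi_t \colon H^*(P_0;\Z) \to H^*(P_t;\Z)$ which extends $\theta_t$ and preserves $\xi$, $\delta$ and $\zeta$. Moreover, $s_n(P_t)=s_n(P_0)$.
\end{lem}

\begin{proof}
As $\theta_t(v_0)=v_t$, the map $\theta_t$ extends to an isomorphism $H^*(B(v_0);\Z) \to H^*(B(v_t);\Z)$ preserving $\xi$ and $\delta$. Put $\rho_i' := \rho_i+2g$, so that $\eta+\rho_i = \zeta+\rho_i'$. We expand
$$ \sum_i e^{\rho'_i} = e^{2g}\bigl(ke^{-G}+e^{-\delta}+2\cosh(\delta+g)+2\cosh\beta\bigr) $$
in powers of $H$.

We have $3\delta^2+2\beta^2 = 5v_t^2=-5\omega$ and $\delta^4=\beta^4=0$. So the term of order zero is
$$ k+3\cosh\delta+2\cosh\beta-\sinh\delta = m-\tfrac52\omega-\sinh\delta. $$
Since $g\omega=0$, the term of order one is
$$ 2g(m-\sinh\delta)-kG+2g\sinh\delta, $$
which vanishes by \eqref{eq:g}. The term of order two is a multiple of $\omega$, and it does not involve $v_t$ because $\omega v_t=0$. There are no further terms. Hence
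\begin{equation} \label{eq:ch}
\sum_i e^{\rho_i'} = m-\sinh\delta+\omega\,\Theta(\xi,\delta)
\end{equation}
for a polynomial $\Theta$ independent of $t$.

It follows that our isomorphism preserves all symmetric functions of the $\rho_i'$. It therefore preserves the relation $\prod(\zeta+\rho_i')=0$ and extends to the required map $\psi_t$. This map preserves the orientation class $\omega\xi\delta\zeta^{m-1}$ and the class $s_n(P_t)=\sum(\zeta+\rho_i')^n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sn}]
By \eqref{eq:cover} we have $s_n(X_t) = 2s_n(P_t)+2(1-2^n)\eta^n$, where on $P_t$
$$ \eta^n = \zeta^n+2n\,g\zeta^{n-1}+4\tbinom n2 g^2\zeta^{n-2}. $$
By Lemma~\ref{lem:P}, only the middle term of this expansion can depend on $t$. By \eqref{eq:ch}, the first three power sums of the $\rho_i'$ are $-\delta$, $0$ and $-\delta^3$ modulo $\omega$. So, modulo $\omega$, the part of $\prod(1+\rho_i')^{-1}$ in $H^6$ is that of $\exp(\delta+\delta^3/3)$, namely $\delta^3/2$. Applying \eqref{eq:bundle} to $\zeta$ and the $\rho_i'$ gives
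$$ g\zeta^{n-1} = \tfrac12\, g\delta^3 = \tfrac12\, g\delta(2\xi+v_t)^2 = 2\,g \cdot v_t = 2k(1+4t). \qedhere $$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ring}]
Let $X := X(0)$ and $P := P(0)$ be the varieties obtained from the zero class $v=0$. Let $T:=\C^*$ act on them over $S$, with weights $\pm1$ on $u_\pm$, weights $\mp1$ on $q_\pm$, and weight zero on the other coordinates. If $L_t^\times \to S$ is the principal $T$-bundle of class $v_t$, then
$$ X_t = (X \times_S L_t^\times)/T, \qquad P_t = (P \times_S L_t^\times)/T. $$

We first find the fixed set $X^T$. It lies over the two sections $u_+u_-=0$. On either section we normalise the non-zero coordinate $u_\pm$ to $1$. Then the $x_i$ have weight zero, while $w$, $p_\pm$ and $q_\pm$ have weights in $\{1,-1\}$. So $X^T$ consists of two copies of $Y_k \times \PP^1$ and some projective bundles over $S \times \PP^1$. These bundles lie in the ramification divisor, because \eqref{eq:X} has weight zero.

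By Frankel's theorem \cite{Fra}, $X$ and $X^T$ have the same total Betti number over every field. As $H^*(X^T;\Z)$ is torsion-free, so is $H^*(X;\Z)$. It follows that $H_T^*(X;\Z)$ is free over $H^*(BT;\Z)=\Z[\tau]$ and injects into $H^*(X^T;\Z)[\tau]$. Let $K_T$ be the part of $H^*_T(X;\Z)$ which is anti-invariant under the covering involution. From the description of $X^T$ and from \eqref{eq:kills} we obtain
\begin{equation} \label{eq:killsT}
H^{>0}(S;\Z) \cdot K_T = 0.
\end{equation}

Up to homotopy, $X_t$ is a circle bundle over the Borel construction of $X$. With a suitable sign for $\tau$, its Euler class is $\pm(\tau-v_t)$. This class divides $\tau^3$, so multiplication by it is injective, both integrally and modulo every prime. The Gysin sequence now shows that
$$ H^*(X_t;\Z) = H_T^*(X;\Z)/(\tau-v_t) $$
and that this ring is torsion-free. The same holds for $P_t$. Let $\bar K$ be the image of $K_T$ in $(K_T \otimes \Q)/\tau$. By \eqref{eq:killsT},
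$$ H^*(X_t;\Q) = \Lambda_t \otimes \Q, \qquad \text{where } \Lambda_t := H^*(P_t;\Z) \oplus \bar K. $$
Splitting twice an integral class into its invariant and anti-invariant parts shows that
\begin{equation} \label{eq:between}
\Lambda_t \subset H^*(X_t;\Z) \subset \tfrac12\Lambda_t.
\end{equation}

We claim that $\psi_t \oplus \mathrm{id} \colon \Lambda_0 \to \Lambda_t$ is rationally a ring isomorphism. By \eqref{eq:killsT}, the action of $H^*(P_t)$ on $\bar K$ is determined by the action of $\xi$, $\delta$ and $\zeta$, which does not depend on $t$.

It remains to consider the product of two classes $\kappa,\kappa' \in K_T$. This product lies in $H_T^*(P;\Q)$ and is annihilated by $H^{>0}(S)$. As $H_T^*(P;\Q)$ is free over $H^*(S;\Q)$, we have
$$ \kappa\kappa' = \omega\,\Phi(\xi,\delta,\zeta,\tau) $$
for some polynomial $\Phi$. Its image in $H^*(P_t;\Q)$ is $\omega\,\Phi(\xi,\delta,\zeta,0)$, since $\omega v_t=0$. These images correspond under $\psi_t$, which proves the claim.

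There are only finitely many lattices between $\Lambda_0$ and $\frac12\Lambda_0$, so the lemma follows from \eqref{eq:between}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The implication (3) $\Rightarrow$ (1) follows from the Hodge decomposition, and (1) $\Rightarrow$ (2) is clear. Assume (2). By Theorem~\ref{thm:mod-sn} we have $\lambda = \lambda'+a s_n$, where $\lambda'$ is a combination of the $\chi^p$ and $a \in \Q$. This proves the statement for $3 \leq n \leq 8$.

Let $n \geq 9$. By Lemmas~\ref{lem:ring} and~\ref{lem:finite}, infinitely many of the $X_t$ have the same homotopy type. On these, $\lambda$ and $\lambda'$ take finitely many values, while $s_n$ takes infinitely many by Lemma~\ref{lem:sn}. Hence $a=0$.
\end{proof}

\section{Examples where $|\sM_{\proj}(M)| = \infty$} \label{sec:infinite}

In this section we prove Theorem~\ref{thmC}, using conic bundles whose discriminants are highly divisible. We first construct their bases.

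\begin{lem} \label{lem:surface}
For each odd $m \geq 3$ there is a rational elliptic surface $\Sigma_m$ with $b_2=10$ whose fibre class $F$ is divisible by $m$. It carries a line bundle $A$ which is non-trivial on the general fibre and satisfies $A^2 \cong \sO(N)$. Here $N$ is a disjoint union of at most eight smooth rational $(-2)$-curves contained in fibres.
\end{lem}

\begin{proof}
Let $E$ be an elliptic curve with a point $\epsilon$ of order $m$. The dihedral group $D$ of order $2m$ acts on $E \times \PP^1$ by
$$ (z,w) \mapsto (z+\epsilon,e^{2\pi i/m}w), \qquad (z,w) \mapsto (-z,1/w). $$
The rotations act freely and each reflection has eight fixed points. So the quotient has eight nodes, and we let $\Sigma_m$ be its minimal resolution. This surface is uniruled with $b_1=0$, hence rational, and $b_2=2+8$. Its fibration over $\PP^1/D$ has a fibre of multiplicity $m$ over the image of $w=0$.

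Let $E' \to E$ be an isogeny of degree two. As $m$ is odd, the action of $D$ lifts to $E' \times \PP^1$. We obtain an unramified double cover of the complement of the eight exceptional curves, which restricts to $E' \to E$ on the general fibre. Its extension over $\Sigma_m$ defines $A$ and $N$.
\end{proof}

Let $\Delta=F_1+F_2$ be the sum of two general fibres. Let $\sigma_\Delta$ and $\sigma_N$ be equations for $\Delta$ and $N$, and consider the smooth threefold
$$ W_m' := \{\sigma_\Delta x_1^2+\sigma_N x_2^2+x_3^2=0\} \subset \PP(-F,-A,0) $$
over $\Sigma_m$. Its singular fibres are pairs of lines, and they lie over $\Delta \cup N$. Over each $F_i$ the monodromy exchanges the two lines. Over each component of $N$ they sweep out two $\PP^1$-bundles, each with normal degree $-1$ on the lines. We contract one bundle from each such pair along its lines. These are extremal contractions over $\Sigma_m$. The result is a variety $W_m$ and a conic bundle $\pi \colon W_m \to \Sigma_m$ with discriminant $\Delta$.

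We identify $\Lambda := H^2(\Sigma_m;\Z)$ with its pull-back, and put $y := -K_{W_m/\Sigma_m}$. The preimage of a general very ample curve $C \subset \Sigma_m$ is a ruled surface blown up in $\Delta \cdot C$ points. Its signature is $-\Delta \cdot C$, and the class of its normal bundle has square zero. Hence for $a,b \in \Lambda$ we have
\begin{equation} \label{eq:conic}
yab = 2\,a \cdot b, \qquad y^2a=-2\,F \cdot a, \qquad p_1(W_m)\,a = -6\,F \cdot a.
\end{equation}
The rational class $y_0 := y+F/2$ therefore satisfies
\begin{equation} \label{eq:y0}
y_0ab=2\,a \cdot b, \qquad y_0^2a=0, \qquad y_0^3=y^3.
\end{equation}

\begin{lem} \label{lem:W}
The threefolds $W_m$ are simply connected and have finitely many homotopy types.
\end{lem}

\begin{proof}
The fibres of $\pi$ are reduced conics and the base is rational. So $W_m$ is simply connected, and $H^2(W_m;\Z)$ is its Picard group. The monodromy along $\Delta$ rules out a rational section, and the preimage of every irreducible curve is irreducible. Hence $H^2(W_m;\Z)=\Lambda \oplus \Z y$. The Euler characteristic is $24$, so $b_3=0$.

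As in \cite{AM}, the torsion of $H^3(W_m;\Z)$ is the Brauer group of $W_m$. Each of its elements comes from a Brauer class of the function field of $\Sigma_m$ which is ramified at most along $F_1$ and $F_2$. Each residue is zero or the class of the monodromy. Since $\Sigma_m$ has trivial Brauer group, there are at most four such classes. By Poincar\'e duality, only finitely many graded groups $H_*(W_m;\Z)$ occur.

Next we show that $y^3$ takes finitely many values. The corresponding number on $W_m'$ is a universal linear combination of $F^2=0$, $F \cdot A=0$ and $A \cdot A=N^2/4$. Each contraction changes it by intersection numbers on the contracted surface. These are determined by the degrees $0$, $-1$ and $0$ of $F$, $A$ and $K_{\Sigma_m}$ on a component of $N$, so they do not depend on $m$.

The lattice $\Lambda$ is odd and unimodular of signature $(1,9)$ for every $m$. By \eqref{eq:y0}, the cubic form on $H^2(W_m;\Z) = \Lambda \oplus \Z(y_0-F/2)$ depends only on $y^3$ and on the class of $F$ modulo $2$. Since $b_3=0$, this form determines the cohomology ring modulo torsion. Now apply Lemma~\ref{lem:finite}.
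\end{proof}

Following \cite[Section 3]{CM}, the {\em divisibility} of a non-zero element of a lattice is the largest integer by which it can be divided. As in \cite[Section 4]{CM}, we measure it after passing to an auxiliary lattice which every equivalence respects.

\begin{proof}[Proof of Theorem~\ref{thmC}]
Put $M_m := W_m \times (\PP^1)^{n-3}$. By \eqref{eq:y0}, a class in $H^2(M_m;\C)$ with square zero is of one of three kinds. It is an isotropic vector of $\Lambda \otimes \C$, a multiple of $y_0$, or a class pulled back from one factor $\PP^1$. The isotropic vectors form the only component of this set of dimension greater than one, and they span $\Lambda \otimes \C$. Thus the primitive sublattice $\Lambda \subset H^2(M_m;\Z)$ is determined by the cohomology ring.

Let $d(M_m)$ be the divisibility of
$$ \bigl(a \mapsto p_1(M_m)\,a\bigr) \in \Hom\bigl(\Lambda, H^6(M_m;\Z)/\mathrm{tors}\bigr). $$
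It is a homeomorphism invariant, because rational Pontryagin classes are \cite{No}. By \eqref{eq:conic} the homomorphism is non-zero, and by Lemma~\ref{lem:surface} it is divisible by $m$. So $d(M_m) \geq m$.

By Lemma~\ref{lem:W}, infinitely many of the $M_m$ are homotopy equivalent to one simply connected manifold $M$. The invariant $d$ is unbounded on them, and so $|\sM_{\proj}(M)|=\infty$.
\end{proof}

\small
\begin{thebibliography}{DGMS75}

\bibitem[AM72]{AM} M.~Artin and D.~Mumford. Some elementary examples of unirational varieties which are not rational. {\em Proc. London Math. Soc. (3)}, 25:75--95, 1972.

\bibitem[CM17]{CM} D.~Crowley and T.~Macko. On the cardinality of the manifold set. arXiv preprint, 2017.

\bibitem[Cor81]{Co} M.~Cornalba. Una osservazione sulla topologia dei rivestimenti ciclici di variet\`a algebriche. {\em Boll. Un. Mat. Ital. A (5)}, 18:323--328, 1981.

\bibitem[CT18]{CT} P.~Cascini and L.~Tasin. On the Chern numbers of a smooth threefold. {\em Trans. Amer. Math. Soc.}, 370:7923--7958, 2018.

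\bibitem[DGMS75]{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan. Real homotopy theory of K\"ahler manifolds. {\em Invent. Math.}, 29:245--274, 1975.

\bibitem[Fan97]{Fa} F.~Fang. Topology of complete intersections. {\em Comment. Math. Helv.}, 72:466--480, 1997.

\bibitem[FM88]{FM} R.~Friedman and J.~W. Morgan. Algebraic surfaces and $4$-manifolds: some conjectures and speculations. {\em Bull. Amer. Math. Soc.}, 18:1--19, 1988.

\bibitem[Fra59]{Fra} T.~Frankel. Fixed points and torsion on K\"ahler manifolds. {\em Ann. of Math. (2)}, 70:1--8, 1959.

\bibitem[Fre82]{Fr} M.~H. Freedman. The topology of four-dimensional manifolds. {\em J. Differential Geom.}, 17:357--453, 1982.

\bibitem[Hir54]{Hi} F.~Hirzebruch. Some problems on differentiable and complex manifolds. {\em Ann. of Math. (2)}, 60:213--236, 1954.

\bibitem[Kah68]{Ka} P.~J. Kahn. Chern numbers and oriented homotopy type. {\em Topology}, 7:69--93, 1968.

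\bibitem[Kot08]{Ko08} D.~Kotschick. Chern numbers and diffeomorphism types of projective varieties. {\em J. Topol.}, 1:518--526, 2008.

\bibitem[Kot12]{Ko12} D.~Kotschick. Topologically invariant Chern numbers of projective varieties. {\em Adv. Math.}, 229:1300--1312, 2012.

\bibitem[LW82]{LW} A.~S. Libgober and J.~W. Wood. Differentiable structures on complete intersections I. {\em Topology}, 21:469--482, 1982.

\bibitem[Nov65]{No} S.~P. Novikov. Topological invariance of rational classes of Pontrjagin. {\em Dokl. Akad. Nauk SSSR}, 163:298--300, 1965.

\bibitem[ST16]{ST16} S.~Schreieder and L.~Tasin. Algebraic structures with unbounded Chern numbers. {\em J. Topol.}, 9:849--860, 2016.

\bibitem[ST19]{ST19} S.~Schreieder and L.~Tasin. K\"ahler structures on spin $6$-manifolds. {\em Math. Ann.}, 373:397--419, 2019.

\bibitem[Sul77]{Su} D.~Sullivan. Infinitesimal computations in topology. {\em Inst. Hautes \'Etudes Sci.\ Publ. Math.}, 47:269--331, 1977.

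\end{thebibliography}

\end{document}
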